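\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{proposition}{\bf Proposition}[section]
\newtheorem{definition}[proposition]{\bf Definition}
\newtheorem{theorem}[proposition]{\bf Theorem}
\newtheorem{lemma}[proposition]{\bf Lemma}
\newtheorem{theoremintro}{\bf Theorem}

\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\p{{\mathbb P}}
\def\J{\mathcal{J}}
\def\K{\mathcal{K}}
\def\PC{\mathcal{P}}
\def\Mand{\mathbf{M}}
\def\rat{\mathrm{Rat}}
\def\bif{\mathrm{bif}}
\def\dhyp{\dim_{\mathrm{hyp}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}

\title{Hyperbolic dimension of rational maps with empty Fatou set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in every degree $d\geq2$ there are rational maps whose Julia set is the whole Riemann sphere and whose hyperbolic dimension is smaller than $2$. Such maps exist near every point of the maximal bifurcation locus of $\rat_d$. They form there a set of Hausdorff dimension at least $4d$, and their hyperbolic dimensions fill an interval ending at $2$. The proof combines a renormalization having a Julia set of positive area with a uniform estimate of Poincar\'e series.
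\end{abstract}

\maketitle

\section{Introduction.}

Let $f$ be a rational map of degree $d\geq2$, with Julia set $\J_f$. The \emph{hyperbolic dimension} $\dhyp(f)$, introduced by Shishikura \cite{Sh}, is the supremum of the Hausdorff dimensions of the compact invariant sets on which $f$ is expanding. It is also the least exponent of a conformal measure for $f$, and the Hausdorff dimension of the radial Julia set of $f$ (see \cite{DU,Pr1,McM3}). The equality
\begin{equation}\label{eq:bowen}
\dhyp(f)=\dim_H\J_f
\end{equation}
holds for geometrically finite maps \cite{McM3} and under various weak hyperbolicity assumptions \cite{GS,RLS}. Whether it holds for all rational maps was an open question until Avila and Lyubich \cite{AL1,AL2} found quadratic polynomials whose Julia set has positive area and whose hyperbolic dimension is less than $2$.

In this paper we consider the question for maps with $\J_f=\p^1$: must such a map have hyperbolic dimension $2$? To our knowledge this case has remained open. Its counterpart in Sullivan's dictionary has a positive answer. A finitely generated Kleinian group whose limit set is the sphere has critical exponent $2$, by the tameness theorem \cite{Ag,CG} and the work of Canary \cite{Ca}, so its conical limit set has dimension $2$ by the theorem of Bishop and Jones \cite{BJ}. On the other hand, Urba\'nski and Zdunik \cite{UZ} showed that the answer is negative for some exponential maps, using the fast escape of the singular value to the essential singularity.

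We show that the answer is negative for rational maps of every degree. Let $T_\bif$ be the bifurcation current of the space $\rat_d$ of degree $d$ rational maps. The \emph{maximal bifurcation locus} $\supp(T_\bif^{2d-2})$ is the closure of the set of maps all of whose critical points are preperiodic to repelling cycles \cite{BE,BG}. In particular it is not empty, and it contains all Latt\`es maps of degree $d$.

\begin{theoremintro}\label{tm:main}
Let $d\geq2$ and let $\Omega\subset\rat_d$ be an open set which meets $\supp(T_\bif^{2d-2})$. There exists $\delta_0<2$ such that, for every $\delta\in[\delta_0,2]$, there is $f\in\Omega$ with
$$\J_f=\p^1\quad\text{and}\quad\dhyp(f)=\delta.$$
\end{theoremintro}

For $\delta<2$, such a map has a conformal measure of exponent $\delta$ whose support is the sphere, and its radial Julia set has dimension $\delta$. The number $\delta_0$ is not explicit, and we do not determine the infimum of $\dhyp$ over maps with empty Fatou set.

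\medskip

The proof gives different roles to the critical points. One of them belongs to a small copy of an Avila--Lyubich Julia set, and the others land on a hyperbolic set. Borrowing a term from \cite{AL1}, we say that a holomorphic family is \emph{of black hole type} if it has a persistent cycle $\K_\lambda$ of such copies (see Definition \ref{def:bh}). The analytic part of the paper is the following result.

\begin{theoremintro}\label{tm:gap}
Let $(f_\lambda)_{\lambda\in\Lambda}$ be a family of black hole type, and let $X_\lambda$ be a hyperbolic set of $f_\lambda$ which moves holomorphically and is disjoint from $\K_\lambda$. For $k\geq1$, let $\Gamma_k$ be the set of $\lambda\in\Lambda$ such that $f_\lambda^k$ maps into $X_\lambda$ all the critical points of $f_\lambda$ lying outside $\K_\lambda$. Then
\begin{enumerate}
\item $\J_{f_\lambda}=\p^1$ and $\dhyp(f_\lambda)<2$ for every $\lambda\in\Gamma_k$,
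\item the function $\lambda\mapsto\dhyp(f_\lambda)$ is continuous on $\Gamma_k$.
\end{enumerate}
\end{theoremintro}

Theorem \ref{tm:gap} is proved in Section 3. Since $\K_\lambda$ has positive area, it absorbs Lebesgue measure as a Fatou component would, and the Poincar\'e series converges at the exponent $2$. We cut backward orbits into excursions near the postcritical set and show that the sum over a single excursion converges, uniformly in $\lambda$, at some exponent below $2$. Interpolation then makes the whole series converge below $2$. The principle of lowering the exponent from an area estimate comes from \cite{AL1}, where it is applied to the successive renormalization levels of a quadratic-like map.

\medskip

The maps of Theorem \ref{tm:gap} are plentiful. Recall that $\rat_d$ has real dimension $4d+2$.

\begin{theoremintro}\label{tm:dim}
For every open set $\Omega\subset\rat_d$ which meets $\supp(T_\bif^{2d-2})$,
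$$\dim_H\{f\in\Omega\ |\ \J_f=\p^1\text{ and }\dhyp(f)<2\}\geq4d.$$
\end{theoremintro}

Section 4 contains the proofs of Theorems \ref{tm:main} and \ref{tm:dim}. We construct hypersurfaces of black hole type in $\rat_d$ using McMullen's universality of the Mandelbrot set \cite{McM2}. They are leaves of the tubes of Mandelbrot sets constructed by Gauthier \cite{G2}. Theorem \ref{tm:dim} follows by transferring hyperbolic sets to the parameter space, as in \cite{Sh,G1}. For Theorem \ref{tm:main}, we build continua in $\Gamma_k$ along which the hyperbolic dimension goes from at most $\delta_0$ to nearly $2$.

\section{Preliminaries.}

Distances, balls $B(z,r)$, areas and norms of derivatives $|Df|$ refer to the spherical metric. We write $C(f)$ for the critical set of $f$, and $\PC(f)$ for the closure of $\bigcup_{n\geq1}f^n(C(f))$. The letters $c$ and $C$ denote positive constants which may change from line to line.

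Koebe's theorems hold in the spherical metric, with uniform constants, for univalent maps omitting two points at a definite distance from each other. This applies to the inverse branches of the iterates of $f$ on a ball disjoint from $\PC(f)$, since they omit the critical values of $f$. We also use that, if $\J_f=\p^1$, every nonempty open set is mapped onto $\p^1$ by some iterate of $f$.

\subsection{Hyperbolic sets and conformal measures.}
A \emph{hyperbolic set} of $f$ is a compact set $X$ such that $f(X)\subset X$ and $|Df^n|>1$ on $X$ for some $n\geq1$. A probability measure $\mu$ is \emph{$t$-conformal} if $\mu(f(A))=\int_A|Df|^t\,d\mu$ for every Borel set $A$ on which $f$ is injective. If $\J_f=\p^1$, such a measure has full support. The next result can be found in \cite{DU,Pr1} and \cite[\S2]{McM3}.

\begin{theorem}[Denker--Urba\'nski, Przytycki]\label{tm:DU}
Every rational map $f$ of degree at least $2$ has a conformal measure of exponent $\dhyp(f)$.
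\end{theorem}

Hyperbolic sets are stable (see \cite[\S1]{Sh}). If $X$ is a hyperbolic set of $f_{\lambda_0}$ in a holomorphic family, there is a holomorphic motion $h_\lambda:X\to\p^1$, defined for $\lambda$ near $\lambda_0$, such that $f_\lambda\circ h_\lambda=h_\lambda\circ f_{\lambda_0}$ and $X_\lambda:=h_\lambda(X)$ is hyperbolic. Over a smaller neighborhood, $h_\lambda$ extends to a holomorphic motion of $\p^1$ \cite{BR,Mi}. Given $\alpha<1$, the maps $h_\lambda^{\pm1}$ are uniformly $\alpha$-H\"older for $\lambda$ close to $\lambda_0$. In particular, $\dhyp$ is lower semicontinuous. In the same way, a holomorphic map which is uniformly close to $f_{\lambda_0}$ on a neighborhood of $X$ has a hyperbolic set of dimension close to $\dim_HX$.

Set $Q_\zeta(z):=z^2+\zeta$ and let $\Mand$ be the Mandelbrot set. The following is proved in \cite{Sh}.

\begin{theorem}[Shishikura]\label{tm:Sh}
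For every $\delta<2$ there is $\zeta\in\partial\Mand$ with $\dhyp(Q_\zeta)>\delta$.
\end{theorem}

The \emph{Poincar\'e series} of a rational or quadratic-like map $f$ at a point $z\notin\PC(f)$ is
$$\Xi_t(f,z):=\sum_{n\geq0}\ \sum_{f^n(y)=z}|Df^n(y)|^{-t}.$$
By Koebe's theorem, its values at nearby points are comparable.

\subsection{Quadratic-like maps.}
We refer to Douady and Hubbard \cite{DH} for quadratic-like maps $g:U\to V$, their filled Julia sets $K(g)$ and their analytic families. If $K(g)$ is connected, $g$ is hybrid equivalent to a unique $Q_\zeta$. In an analytic family, the parameters for which the map is hybrid equivalent to a given $Q_\zeta$, $\zeta\in\Mand$, form an analytic set. We use \cite[Lemma 4.2]{McM2} in the following form.

\begin{lemma}[McMullen]\label{lm:McM}
There is $\eta_0>0$ with the following property. Let $F_\zeta(z)$ be holomorphic on $\D_{20}\times\D_{20}$, with $F_\zeta'(0)=0$ and $|F_\zeta(z)-Q_\zeta(z)|<\eta_0$. Then there is a homeomorphism $\phi$ from $\Mand$ onto the set of parameters for which the orbit of $0$ stays in $\D_{20}$, such that $F_{\phi(\zeta)}$ is hybrid equivalent to $Q_\zeta$ and $|\phi(\zeta)-\zeta|<1/2$.
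\end{lemma}

\begin{theorem}[Avila--Lyubich]\label{tm:AL}
There is $\zeta_*\in\Mand$ such that every quadratic-like map $g:U\to V$ hybrid equivalent to $Q_{\zeta_*}$ has the following properties:
\begin{enumerate}
\item $K(g)$ has empty interior and positive area, and $\PC(g)$ is a Cantor set,
\item there is $t<2$ such that $\Xi_t(g,w)<\infty$ for all $w\in V\setminus K(g)$.
\end{enumerate}
\end{theorem}

Indeed, \cite[Theorem 1.1]{AL2} gives an infinitely renormalizable $Q_{\zeta_*}$ with stationary combinatorics, a priori bounds and a Julia set of positive area. These properties are preserved by quasiconformal conjugacy, and they imply (1) (see \cite[\S2]{AL1}). For such a quadratic-like map, Theorems C and D of \cite{AL1} state that the critical exponent of the Poincar\'e series equals the hyperbolic dimension and is less than $2$.

\begin{definition}\label{def:bh}
A holomorphic family $(f_\lambda)_{\lambda\in\Lambda}$ of degree $d$ rational maps, parametrized by a complex manifold, is \emph{of black hole type} if there are $p\geq1$ and an analytic family of quadratic-like restrictions $g_\lambda=f_\lambda^p:U_\lambda\to V_\lambda$, with all $V_\lambda$ in a fixed bounded subset of $\C$, such that for every $\lambda$:
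\begin{enumerate}
\item $g_\lambda$ is hybrid equivalent to $Q_{\zeta_*}$ and its critical point belongs to $C(f_\lambda)$,
\item the sets $f_\lambda^j(K_\lambda)$, $0\leq j<p$, are pairwise disjoint, where $K_\lambda:=K(g_\lambda)$.
\end{enumerate}
We set $\K_\lambda:=\bigcup_{j<p}f_\lambda^j(K_\lambda)$.
\end{definition}

Since $g_\lambda$ has degree $2$, the set $\K_\lambda$ contains only one critical point of $f_\lambda$.

\subsection{Strictly postcritically finite maps.}\label{sec:pcf}
A rational map $f$ is \emph{strictly postcritically finite} if each critical orbit lands on a repelling cycle. Then $\J_f=\p^1$, and $\dhyp(f)=2$ since \eqref{eq:bowen} holds for $f$. We recall two results of \cite{Ma}.

\begin{theorem}[Ma\~n\'e]\label{tm:Mane}
\begin{enumerate}
\item Each boundary component of a Siegel disc or Herman ring of a rational map lies in the $\omega$-limit set of a recurrent critical point.
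\item If $f$ is strictly postcritically finite, every compact forward invariant set disjoint from $C(f)$ is hyperbolic.
\end{enumerate}
\end{theorem}

Set $m:=2d-2$. Let $f_0\in\rat_d$ be strictly postcritically finite, with simple critical points $c_1,\ldots,c_m$, and choose $k_0\geq1$ such that all the points $a_i:=f_0^{k_0}(c_i)$ are periodic. We choose the coordinate on $\p^1$ so that $\infty\notin C(f_0)\cup\PC(f_0)$. The points $c_i$ and $a_i$ depend holomorphically on the map $f_\lambda$ near $f_0$, and we set
$$x_i(\lambda):=f_\lambda^{k_0}(c_i(\lambda))-a_i(\lambda).$$
We call $f_0$ \emph{transverse} if $dx_1,\ldots,dx_m$ are independent at $f_0$. In that case we complete these functions to local coordinates $\lambda=(x_1,\ldots,x_m,\tau)$ centered at $f_0$, with $\tau\in\C^3$. The following is proved in \cite{BE} (see also \cite[Theorem 0.1]{Du}).

\begin{theorem}[Buff--Epstein]\label{tm:BE}
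Transverse strictly postcritically finite maps are dense in $\supp(T_\bif^{2d-2})$.
\end{theorem}

\section{Poincar\'e series in families of black hole type.}

This section is devoted to Theorem \ref{tm:gap}. Its main step is Proposition \ref{prop:exc}, which bounds the contribution of the orbits staying close to the postcritical set.

\subsection{Technical lemmas.}

\begin{lemma}\label{lm:shrink}
Assume that $\J_f=\p^1$, and let $Y$ be a compact set with $\dist(Y,\PC(f))\geq2r>0$. Consider maps $\tilde f\in\rat_d$ with $\dist(Y,\PC(\tilde f))\geq2r$, and points $y$ with $\tilde f^n(y)\in Y$.
\begin{enumerate}
\item For every $M$ there is $n_0$ such that $|D\tilde f^n(y)|\geq M$ if $n\geq n_0$ and $\tilde f$ is close enough to $f$.
\item There is $c>0$ such that $|D\tilde f^n(y)|\geq c$ for all $n\geq0$, if $\tilde f$ is close enough to $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $|D\tilde f^n(y)|<M$, Koebe's theorem gives $\rho>0$, independent of $n$, $y$ and $\tilde f$, such that $\tilde f^n(B(y,\rho))\subset B(\tilde f^n(y),r)$. Choose $n_0$ such that $f^{n_0}$ maps every ball of radius $\rho/2$ onto $\p^1$. For $\tilde f$ close to $f$, the map $\tilde f^{n_0}$ sends every ball of radius $\rho$ onto $\p^1$. Hence $n<n_0$, which proves (1). Item (2) follows from (1) with $M=1$ and compactness, since $Y$ contains no critical value of an iterate of $f$.
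\end{proof}

The first two items of the next lemma are a form of the relation between the Poincar\'e exponent and the hyperbolic dimension (compare \cite{Pr2,AL1}).

\begin{lemma}\label{lm:poincare}
Assume that $\J_f=\p^1$, and let $Y$ be a compact set disjoint from $\PC(f)$.
\begin{enumerate}
\item If $\Xi_t(f,z)<\infty$ for some $z\in Y$, then $\dhyp(f)\leq t$.
\item If $t>\dhyp(f)$, then $\Xi_t(f,\cdot)$ is bounded on $Y$.
\item If $f$ has a compact forward invariant set $\K\neq\p^1$ of positive area, then $\Xi_2(f,\cdot)$ is bounded on $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $X$ be a hyperbolic set. There is $r>0$ such that, for all $x\in X$ and $n\geq1$, the branch of $f^{-n}$ sending $f^n(x)$ to $x$ is defined and has bounded distortion on $B(f^n(x),2r)$. Let $Z$ be a finite $r$-dense set of iterated preimages of $z$. The series $\Xi_t$ converges at each point of $Z$. Every $x\in X$ is within distance $C|Df^n(y)|^{-1}$ of some $y\in f^{-n}(Z)$, and $\sum_{y\in f^{-n}(Z)}|Df^n(y)|^{-t}\to0$. Thus $\dim_HX\leq t$.

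(2) Let $\mu$ be a conformal measure of exponent $\delta:=\dhyp(f)$. Let $z\in Y$ and let $B$ be a small ball centered at $z$. For each branch $\psi$ of $f^{-n}$ on $B$, the number $\mu(\psi(B))$ is comparable to $|D\psi(z)|^\delta\mu(B)$. For fixed $n$ the sets $\psi(B)$ are disjoint, so
$$\Xi_t(f,z)\leq\frac{C}{\mu(B)}\int\sum_{n\,:\,f^n(x)\in B}|Df^n(x)|^{-(t-\delta)}\,d\mu(x).$$
Let $n_1<n_2<\cdots$ be the times at which the orbit of $x$ visits $B$. By Lemma \ref{lm:shrink} applied to $\overline B$ with $M=2$, we have $|Df^{n_i}(x)|\geq c$ and $|Df^{n_{i+n_0}}(x)|\geq2|Df^{n_i}(x)|$. The integrand is therefore bounded, and $\Xi_t(f,z)<\infty$. Koebe's theorem and compactness give a bound on $Y$.

(3) The sets $W_n:=f^{-n-1}(\K)\setminus f^{-n}(\K)$, $n\geq0$, are pairwise disjoint and $f^{-j}(W_n)=W_{n+j}$. Hence
$$\int_{W_n}\Xi_2(f,\cdot)\,d\area=\sum_{j\geq0}\area(W_{n+j})<\infty.$$
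The set $\K$ is nowhere dense, and every ball disjoint from $\K$ is mapped over $\K$ by an iterate of $f$. So $\bigcup_nW_n$ meets every ball in a set of positive area, and $\Xi_2(f,\cdot)$ is finite on a dense set. We conclude again by Koebe's theorem.
\end{proof}

\begin{lemma}\label{lm:loja}
Let $G$ range over a compact subset of $\rat_D$, $D\geq2$. There is $c>0$ such that
$$|DG(y)|\geq c\,\dist\big(G(y),G(C(G))\big)^{1-1/D}\quad\text{for all }y\in\p^1.$$
\end{lemma}

\begin{proof}
Rotate the source and the target so that $y=G(y)=0$. The Taylor coefficients of $G$ of orders $1,\ldots,D$ do not all vanish, so by compactness one of them has a definite size. Cauchy's estimates give $\diam G(B(y,\rho))\geq c\rho^D$ for $\rho\leq\diam\p^1$.

Let $\eta>0$ be the distance in the statement. The inverse branch of $G$ on $B(G(y),\eta)$ which sends $G(y)$ to $y$ omits $C(G)$. By Koebe's theorem, its image contains $B(y,c\eta/|DG(y)|)$. Thus $\eta\geq c(\eta/|DG(y)|)^D$.
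\end{proof}

\subsection{Excursions near the postcritical set.}\label{sec:exc}
We now work under the assumptions of Theorem \ref{tm:gap}. The compact sets $\K_\lambda$ and $f_\lambda^{-k}(X_\lambda)$ are disjoint, forward invariant and upper semicontinuous in $\lambda$. Let $E_\lambda$ be their union. For $\lambda\in\Gamma_k$, it contains $C(f_\lambda)$ and $\PC(f_\lambda)$.

\begin{lemma}\label{lm:sphere}
For $\lambda\in\Gamma_k$, we have $\J_{f_\lambda}=\p^1$.
\end{lemma}

\begin{proof}
As $K_\lambda$ has empty interior, $E_\lambda$ lies in the Julia set. There is thus no critical point in the Fatou set, hence no attracting or parabolic cycle. The critical points which land on $X_\lambda$ are not recurrent, and the remaining one has a totally disconnected $\omega$-limit set. By Theorem \ref{tm:Mane} there is no rotation domain. Sullivan's no wandering domains theorem ends the proof.
\end{proof}

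Fix $\lambda_0\in\Gamma_k$. In the rest of this section, ``$\lambda$ near $\lambda_0$'' means that $\lambda$ lies in a small enough neighborhood of $\lambda_0$ in $\Gamma_k$. For $A\subset\p^1$, let $A^{[n]}$ be the set of points $y$ such that $y,\ldots,f_\lambda^{n-1}(y)\in A$, with $A^{[0]}=\p^1$, and set
$$S_n(A;\lambda,t,z):=\sum_{y\in A^{[n]},\ f_\lambda^n(y)=z}|Df_\lambda^n(y)|^{-t}.$$

By hyperbolicity, there are compact neighborhoods $N'\subset N''$ of $X_{\lambda_0}$ and constants $\kappa>1$, $r_1>0$ such that the following holds for $\lambda$ near $\lambda_0$.
\begin{itemize}
\item $|Df_\lambda^n|\geq c\kappa^n$ on $(N'')^{[n]}$.
\item If $w\in(N')^{[n]}$, the branch of $f_\lambda^{-n}$ sending $f_\lambda^n(w)$ to $w$ is defined on $B(f_\lambda^n(w),2r_1)$, has uniformly bounded distortion there, and takes its values in $(N'')^{[n]}$.
\end{itemize}
Set
$$b_n(\lambda,t):=\sup_{z\in\p^1}S_n(N';\lambda,t,z).$$
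This sequence is submultiplicative in $n$. Each $b_n$ is upper semicontinuous in $(\lambda,t)$, because $N'$ is compact and contains no critical point.

Next, choose pairwise disjoint compact neighborhoods $N_j$ of $f_{\lambda_0}^j(K_{\lambda_0})$, $j\in\mathbb Z/p\mathbb Z$, and $N_\infty$ of $f_{\lambda_0}^{-k}(X_{\lambda_0})$. We take them so small that, for $\lambda$ near $\lambda_0$:
\begin{itemize}
\item $N_0\subset U_\lambda$ and $f_\lambda^k(N_\infty)\subset N'$,
\item $N_1,\ldots,N_{p-1}$ contain no critical point,
\item among these $p+1$ sets, $f_\lambda(N_j)$ meets only $N_{j+1}$, and $f_\lambda(N_\infty)$ meets only $N_\infty$.
\end{itemize}
Let $N$ be their union. It is disconnected, so $N\neq\p^1$. Choose a continuous function $\chi:\p^1\to[0,1]$ which equals $1$ outside $N$ and vanishes near $E_{\lambda_0}$, and set $Y:=\supp\chi$. There is $r>0$ such that $\dist(Y,E_\lambda)\geq2r$ for $\lambda$ near $\lambda_0$, so Lemma \ref{lm:shrink} applies to these maps.

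We call an exponent $t>0$ \emph{admissible} if
\begin{enumerate}
\item[(a)] there is $t'<t$ such that $\Xi_{t'}(g_{\lambda_0},w)<\infty$ for all $w\in N_0\setminus K_{\lambda_0}$, and
\item[(b)] $b_n(\lambda_0,t)<1$ for some $n$.
\end{enumerate}

\begin{lemma}\label{lm:adm}
Every $t$ close enough to $2$ is admissible, and so is every $t>\dhyp(f_{\lambda_0})$.
\end{lemma}

\begin{proof}
Let $\mu$ be an $s$-conformal measure for $f_{\lambda_0}$. It gives a definite mass to each ball of radius $r_1$. The pullbacks of $B(z,r_1)$ associated with the terms of $S_n(N';\lambda_0,s,z)$ are disjoint, so
\begin{equation}\label{eq:bn}
b_n(\lambda_0,s)\leq C\mu\big((N'')^{[n]}\big).
\end{equation}
The set $\bigcap_n(N'')^{[n]}$ is hyperbolic and nowhere dense. By bounded distortion it has no Lebesgue density point, so its area is zero. Taking for $\mu$ the normalized area, we get $b_n(\lambda_0,2)\to0$. Thus (b) holds for $t$ close to $2$, and so does (a) by Theorem \ref{tm:AL}.

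Let now $t>s:=\dhyp(f_{\lambda_0})$. Theorem \ref{tm:DU} and \eqref{eq:bn} give $b_n(\lambda_0,t)\leq C\kappa^{-n(t-s)}$, whence (b). The set $N_0\setminus K_{\lambda_0}$ is disjoint from $\PC(f_{\lambda_0})$, and $\Xi_{t'}(g_{\lambda_0},\cdot)\leq\Xi_{t'}(f_{\lambda_0},\cdot)$ on it. So (a) follows from Lemma \ref{lm:poincare}(2), with $s<t'<t$.
\end{proof}

\begin{proposition}\label{prop:exc}
If $t$ is admissible, there is $C>0$ such that, for all $\lambda$ near $\lambda_0$ and all $z\in Y$,
$$\sum_{n\geq0}S_n(N;\lambda,t,z)\leq C.$$
\end{proposition}

\begin{proof}
Write $f=f_\lambda$. By Lemma \ref{lm:shrink}(2), we may discard the terms with $n\leq\max(p,k)$. An orbit segment contained in $N$ either turns cyclically through $N_0,\ldots,N_{p-1}$ or stays in $N_\infty$. We treat the two cases separately.

\medskip
\emph{Orbits near $\K_\lambda$.} Let $w_0\in N_0\setminus K_{\lambda_0}$. We claim that $\Xi_t(g_\lambda,w)$ is bounded near $(\lambda_0,w_0)$. Take a small polydisc $W\subset\Lambda\times\C$ centered at this point, on which $w\in V_\lambda\setminus K_\lambda$. The critical values of the iterates of $g_\lambda$ lie in $K_\lambda$, so all the branches $y(\lambda,w)$ of all the $g_\lambda^{-n}$ are holomorphic on $W$. They are uniformly bounded, so after shrinking $W$ we have $0<|\partial_wy|\leq C_0$ for all of them. The functions $u:=\log(C_0/|\partial_wy|)$ are pluriharmonic and nonnegative. By Harnack's inequality, $u\geq(t'/t)\,u(\lambda_0,w_0)$ on a neighborhood of $(\lambda_0,w_0)$ which does not depend on the branch. On this neighborhood $\Xi_t(g_\lambda,w)\leq C\,\Xi_{t'}(g_{\lambda_0},w_0)$, and the claim follows from (a).

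Consider now $y$ with $f^n(y)=z$ and $y,\ldots,f^{n-1}(y)\in N_0\cup\cdots\cup N_{p-1}$. Let $i$ and $n-j$ be the first and last times in $[0,n-1]$ at which this orbit is in $N_0$, so that $0\leq i<p$ and $1\leq j\leq p$. Set $w:=f^{n-j}(y)$. Given $z$, there is a bounded number of possible pairs $(j,w)$. Since $f^j(w)\in Y$, the point $w$ lies in a fixed compact subset of $N_0\setminus K_{\lambda_0}$, and $|Df^j(w)|\geq c$. The point $f^i(y)$ is an iterated preimage of $w$ under $g_\lambda$, and it determines $(i,y)$ up to a bounded number of choices. Finally $|Df^i(y)|\geq c$, since $N_1,\ldots,N_{p-1}$ contain no critical point. By the claim, the total contribution of these orbits is bounded.

\medskip
\emph{Orbits in $N_\infty$.} Consider the measure
$$\nu:=\sum_{n\geq0}\ \sum_{w\in(N')^{[n]},\ f^n(w)=z}|Df^n(w)|^{-t}\,\delta_w.$$
By (b) and upper semicontinuity, $b_n(\lambda,t)$ decreases exponentially, uniformly for $\lambda$ near $\lambda_0$. Hence $\nu(\p^1)\leq C$. We show that
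\begin{equation}\label{eq:frostman}
\nu(B(v,\eta))\leq C\eta^t\quad\text{for all }v\in E_\lambda\text{ and }\eta>0.
\end{equation}
Set $r_2:=\min(r,r_1)$ and $B:=B(v,\eta)$. We may assume that $2\eta\leq r_2$ and $\nu(B)>0$. Let $j$ be the largest integer such that $\diam f^i(B)\leq r_2$ for all $i\leq j$. It is finite by Lemma \ref{lm:sphere}, and $\diam f^j(B)\geq c$.

Let $(w,n)$ index a term of $\nu$ with $w\in B$. For $i\leq j$, the point $f^i(w)$ is within distance $r$ of $f^i(v)\in E_\lambda$, so it differs from $z$. Thus $n>j$ and $w\in(N')^{[j]}$. As $B$ is connected, it lies in the univalent pullback of $B(f^j(w),2r_1)$ containing $w$. Therefore $f^j$ is injective with bounded distortion on $B$, and $|Df^j|\geq c/\eta$ on $B$. The map $(w,n)\mapsto(f^j(w),n-j)$ sends the terms of $\nu|_B$ injectively to terms of $\nu$. This gives $\nu(B)\leq C\eta^t\nu(\p^1)$, and proves \eqref{eq:frostman}.

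Set $G:=f^k$ and $D:=d^k$. If $y\in N_\infty^{[n]}$ and $n>k$, then $G(y)\in(N')^{[n-k]}$. The map $G$ has at most $2D-2$ critical values, and they lie in $E_\lambda$. Using Lemma \ref{lm:loja}, and then \eqref{eq:frostman} on dyadic annuli, we obtain
\begin{align*}
\sum_{n>k}S_n(N_\infty;\lambda,t,z)&\leq\int\sum_{G(y)=w}|DG(y)|^{-t}\,d\nu(w)\\
&\leq C\sum_{v\in G(C(G))}\int\dist(w,v)^{-t(1-1/D)}\,d\nu(w)\leq C\sum_{j\geq0}2^{-jt/D}.\qedhere
\end{align*}
\end{proof}

\subsection{The return operator: proof of Theorem \ref{tm:gap}.}
For a bounded function $\varphi$ on $Y$ and $z\in Y$, set
\begin{align*}
L_{\lambda,t}\varphi(z)&:=\sum_{n\geq1}\ \sum_{f_\lambda^n(y)=z}\frac{\chi(y)\varphi(y)}{|Df_\lambda^n(y)|^t}\prod_{j=1}^{n-1}\big(1-\chi(f_\lambda^j(y))\big),\\
R_{\lambda,t}(z)&:=\sum_{n\geq0}\ \sum_{f_\lambda^n(y)=z}\frac{1}{|Df_\lambda^n(y)|^t}\prod_{j=0}^{n-1}\big(1-\chi(f_\lambda^j(y))\big).
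\end{align*}
In each term of the Poincar\'e series, insert the factor $1=\chi+(1-\chi)$ at each of the points $y,\ldots,f_\lambda^{n-1}(y)$ and expand. Grouping according to the number $\ell$ of factors $\chi$ gives
\begin{equation}\label{eq:renewal}
\Xi_t(f_\lambda,\cdot)=\sum_{\ell\geq0}L_{\lambda,t}^\ell R_{\lambda,t}\quad\text{on }Y.
\end{equation}
We use the supremum norm on $Y$. The operators are positive, so $\|L_{\lambda,t}^\ell\|=\|L_{\lambda,t}^\ell1\|$. The function $1-\chi$ vanishes outside $N$, and $|Df_\lambda|\geq c$ on $Y$. Proposition \ref{prop:exc} and Lemma \ref{lm:shrink}(2) therefore show that, if $t_0$ is admissible and $t\geq t_0$, then
\begin{equation}\label{eq:bounded}
1\leq R_{\lambda,t}\leq C\quad\text{and}\quad\|L_{\lambda,t}\|\leq C\quad\text{for }\lambda\text{ near }\lambda_0.
\end{equation}
For such $t$ and $\lambda$, formula \eqref{eq:renewal} and Lemma \ref{lm:poincare}(1) give the implication
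\begin{equation}\label{eq:criterion}
\|L_{\lambda,t}^\ell\|<1\text{ for some }\ell\geq1\quad\Longrightarrow\quad\dhyp(f_\lambda)\leq t.
\end{equation}

\begin{proof}[Proof of Theorem \ref{tm:gap}]
(1) In view of Lemma \ref{lm:sphere}, it remains to show that $\dhyp(f_{\lambda_0})<2$. We drop $\lambda_0$ from the notation. The set $\K$ has positive area, so by Lemma \ref{lm:poincare}(3) and \eqref{eq:renewal} the function $u:=\sum_{\ell\geq0}L_2^\ell1$ satisfies $1\leq u\leq C_1$ for some $C_1>1$. Then $L_2u=u-1\leq\theta u$, where $\theta:=1-1/C_1<1$. Hence $\|L_2^\ell\|\leq C_1\theta^\ell$.

By Lemma \ref{lm:adm}, there is an admissible $t_0<2$. Let $0<\beta<1$ and $t:=2(1-\beta)+\beta t_0$. The function $L_t^\ell1$ is a sum of terms $|Df^n(y)|^{-t}$ with nonnegative weights which do not depend on $t$. H\"older's inequality gives
$$\|L_t^\ell\|\leq\|L_2^\ell\|^{1-\beta}\,\|L_{t_0}^\ell\|^\beta\leq C_1\big(\theta^{1-\beta}\|L_{t_0}\|^\beta\big)^\ell.$$
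For $\beta$ small this tends to $0$ as $\ell\to\infty$, and \eqref{eq:criterion} yields $\dhyp(f_{\lambda_0})\leq t<2$.

\medskip
(2) Only upper semicontinuity has to be proved. Let $t>t_0>\dhyp(f_{\lambda_0})$. The exponent $t_0$ is admissible. By Lemma \ref{lm:poincare}(2), the function $\Xi_t(f_{\lambda_0},\cdot)$ is bounded on $Y$. The argument used above for $L_2$ then gives $\ell$ such that $\|L_{\lambda_0,t}^\ell\|<1/2$.

Let $M$ be large and let $n_0$ be given by Lemma \ref{lm:shrink}(1). Write $L_{\lambda,t}=L'_\lambda+L''_\lambda$, where $L'_\lambda$ collects the terms with $n<n_0$. By \eqref{eq:bounded}, for $\lambda$ near $\lambda_0$,
$$\|L''_\lambda\|\leq M^{t_0-t}\|L_{\lambda,t_0}\|\leq CM^{t_0-t},\quad\text{so}\quad\|L_{\lambda,t}^\ell\|\leq\|(L'_\lambda)^\ell1\|+\ell\,C^\ell M^{t_0-t},$$
where $C$ does not depend on $M$. Choose $M$ so that the last term is less than $1/2$. The function $(L'_\lambda)^\ell1(z)$ is a finite sum over simple preimages of $z$ with continuous weights, so it is continuous in $(\lambda,z)$. Its norm is therefore less than $1/2$ for $\lambda$ near $\lambda_0$. By \eqref{eq:criterion}, $\dhyp(f_\lambda)\leq t$ for these parameters.
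\end{proof}

\section{Maps with empty Fatou set in $\rat_d$.}

We fix an open set $\Omega\subset\rat_d$ which meets $\supp(T_\bif^{2d-2})$, and we use the notation of Section \ref{sec:pcf}.

\subsection{Hyperbolic sets of strictly postcritically finite maps.}

\begin{lemma}\label{lm:copies}
Let $f$ be strictly postcritically finite and let $a\in\PC(f)$ be periodic. Let $Z'$ be a nonempty compact subset of a hyperbolic set, contained in a closed ball disjoint from $\PC(f)$. Then there is a hyperbolic set containing $a$ and a sequence of compact sets $Z_j\not\ni a$ converging to $\{a\}$, each of which is the image of $Z'$ under a univalent inverse branch of an iterate of $f$.
\end{lemma}

\begin{proof}
By the density of iterated preimages and Lemma \ref{lm:shrink}, some inverse branch $\psi$ maps the ball into a linearization domain of $a$. Let $\iota$ be the local inverse, fixing $a$, of the first return map of $a$, and set $Z_j:=\iota^j(\psi(Z'))$. The union of the given hyperbolic set, the cycle of $a$ and the forward orbits of the $Z_j$ is compact and forward invariant. It contains no critical point, since no critical orbit meets $Z'$. It is hyperbolic by Theorem \ref{tm:Mane}.
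\end{proof}

\begin{lemma}\label{lm:generic}
There is a transverse strictly postcritically finite map $f_0\in\Omega$ such that $C(f_0)\cap\PC(f_0)=\emptyset$.
\end{lemma}

\begin{proof}
By Theorem \ref{tm:BE}, there is a transverse map in $\Omega$. Apply Lemma \ref{lm:copies} to each $a_i$, taking for $Z'$ a repelling periodic point outside the postcritical set. We get a hyperbolic set containing, for each $i$, a sequence of distinct preperiodic points $y_{i,j}\to a_i$. Let $h_\lambda$ be its motion. In a small coordinate polydisc, the hypersurfaces
$$H_{i,j}:=\{\lambda\ |\ f_\lambda^{k_0}(c_i(\lambda))=h_\lambda(y_{i,j})\}$$
are pairwise disjoint for fixed $i$, and they converge in the $C^1$ topology to $\{x_i=0\}$ as $j\to\infty$. For large indices, the intersections $H_{1,j_1}\cap\cdots\cap H_{i,j_i}$ are thus transverse, and are graphs over the remaining coordinates.

Let $A$ be the proper analytic set where one of the relations $f_\lambda^n(c_i(\lambda))=c_l(\lambda)$, $1\leq n\leq k_0$, holds. A proper analytic subset of a connected manifold contains only finitely many disjoint hypersurfaces meeting a given compact set. We can therefore choose large $j_1,\ldots,j_m$ successively, so that $H_{1,j_1}\cap\cdots\cap H_{i,j_i}\not\subset A$ at each step. Any map in the last intersection and outside $A$ has the required properties, with a larger $k_0$.
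\end{proof}

From now on $f_0$ is given by Lemma \ref{lm:generic}. The first step in the next proof follows the construction of nice sets by Rivera-Letelier \cite{RL}.

\begin{lemma}\label{lm:mesh}
For every $\epsilon>0$, the map $f_0$ has a connected hyperbolic set $X$ such that all components of $\p^1\setminus X$ have diameter at most $\epsilon$.
\end{lemma}

\begin{proof}
Write $f=f_0$. Call a \emph{piece of depth $j$} a component of $f^{-j}(B(c_i,2r))$ for some $i$. Since $C(f)\cap\PC(f)=\emptyset$, Lemma \ref{lm:shrink} and Koebe's theorem give $C$ and $j_0$ such that, for all small $r$, every piece has diameter at most $Cr$, and every piece of depth $j\geq j_0$ has diameter less than $r$. For $r$ small, the pieces of depth $0$ are disjoint from each other and from all pieces of depth $1\leq j<j_0$.

Set $W_0:=\bigcup_iB(c_i,r)$ and $W_{n+1}:=W_0\cup f^{-1}(W_n)$. We check by induction that each component of $W_n$ lies in a piece. If this holds for $n$, each component of $f^{-1}(W_n)$ lies in a piece of positive depth. If such a component meets $B(c_i,r)$, this depth is at least $j_0$, so the component lies in $B(c_i,2r)$. The component of $W_{n+1}$ containing $c_i$ is therefore contained in $B(c_i,2r)$, and the other components of $W_{n+1}$ are components of $f^{-1}(W_n)$. This completes the induction. Thus all components of $W:=\bigcup_nW_n$ have diameter at most $Cr$. The set $\p^1\setminus W$ is compact, forward invariant and disjoint from $C(f)$.

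We now fill in the holes of $W$. Each Jordan curve $\gamma\subset W$ bounds an open disc $D(\gamma)$ of diameter at most $2Cr$. Let $O\supset W$ be the union of these discs, and set $X:=\p^1\setminus O$. We claim that every continuum in $O$ lies in a single $D(\gamma)$. Take a minimal finite cover of it by discs $D(\gamma_i)$. Two of these discs which meet are not nested, so their boundaries meet. Hence $\bigcup_i\gamma_i$ is a continuum in $W$, and we may take for $\gamma$ the outer boundary of a thin polygonal neighborhood of it.

By the claim, the components of $O$ are simply connected and have diameter at most $2Cr$. So $X$ is connected and $2Cr$-dense in $\p^1$. For $r$ small, $f(X)$ is then a continuum of diameter larger than $2Cr$ which avoids $W$. It meets no $D(\gamma)$, so $f(X)\subset X$. By Theorem \ref{tm:Mane}, $X$ is hyperbolic.
\end{proof}

\subsection{Hypersurfaces of black hole type.}
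The next lemma is McMullen's rescaling theorem \cite[Theorem 3.1]{McM2} for a simple critical point. We include the computation because we need its last assertion.

\begin{lemma}\label{lm:window}
Let $(\phi_s)_{s\in\D}$ be a holomorphic family of rational maps with a simple critical point at $0$. Assume that $\J_{\phi_0}=\p^1$, that $0\notin\PC(\phi_0)$ and that the orbit of $\phi_0(0)$ avoids $C(\phi_0)$. Assume also that $\phi_s^k(0)-a(s)$ has a simple zero at $s=0$, where $a(s)$ is a repelling periodic point. Then there are integers $p_n$, nonzero numbers $\epsilon_n\to0$ and nonconstant affine maps $s_n\to0$ such that
$$F_{n,\zeta}(z):=\epsilon_n^{-1}\phi_{s_n(\zeta)}^{p_n}(\epsilon_nz)\longrightarrow z^2+\zeta$$
locally uniformly on $\C^2$. Moreover, for $(\zeta,z)$ in a bounded set and $n$ large, the points $\phi_{s_n(\zeta)}^j(\epsilon_nz)$, $0<j<p_n$, stay at a definite distance from $C(\phi_0)$.
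\end{lemma}

\begin{proof}
Let $q$ and $\omega(s)$ be the period and the multiplier of $a(s)$. Let $\Psi_s:\C\to\p^1$ be the linearizing map, so that $\Psi_s(0)=a(s)$ and $\phi_s^q(\Psi_s(u))=\Psi_s(\omega(s)u)$. By assumption,
$$\phi_s^k(z)=\Psi_s\big(\alpha(s)+\beta(s)z^2+O(z^3)\big),\quad\text{with }\alpha(0)=0,\ \alpha'(0)\neq0,\ \beta(0)\neq0.$$
The map $\Psi_0$ is onto and its critical values lie in $\PC(\phi_0)$. There is thus a holomorphic germ $u(s)$ such that $\Psi_s(u(s)+w)=\gamma(s)w+O(w^2)$, with $\gamma(0)\neq0$.

Write $\omega,\alpha',\beta,\gamma$ for the values at $s=0$, and set $\theta_n(s):=\omega(s)^n\alpha(s)-u(s)$. For $s=O(\omega^{-n})$ we have $\omega(s)^n/\omega^n\to1$. Hence $\theta_n(\omega^{-n}\sigma)\to\alpha'\sigma-u(0)$ locally uniformly in $\sigma$, and $\theta_n$ has a zero $t_n=O(\omega^{-n})$. Set
$$p_n:=k+nq,\qquad\epsilon_n:=\frac1{\beta\gamma\omega^n},\qquad s_n(\zeta):=t_n+\frac{\epsilon_n\zeta}{\alpha'\gamma\omega^n}.$$
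For $s=s_n(\zeta)$ we get $\theta_n(s)=\epsilon_n(\zeta+o(1))/\gamma$, and therefore
$$\phi_s^{p_n}(\epsilon_nz)=\Psi_s\Big(u(s)+\frac{\epsilon_n}{\gamma}\big(z^2+\zeta+o(1)\big)\Big)=\epsilon_n\big(z^2+\zeta+o(1)\big).$$

The intermediate points are uniformly close to the points $\phi_0^j(0)$, $1\leq j\leq k$, or to the points $\phi_0^l(\Psi_0(\omega^{-i}u(0)))$, $i\geq1$, $0\leq l<q$. The latter are preimages of $0$ of positive order, so they are not critical, and they accumulate only on the cycle of $a(0)$. This proves the last assertion.
\end{proof}

We now let the other parameters vary, as in \cite[\S3.2]{G2}. Write $x':=(x_2,\ldots,x_m,\tau)\in\C^{2d}$.

\begin{proposition}\label{prop:tube}
Let $X$ be a hyperbolic set of $f_0$. Every neighborhood of $f_0$ contains a holomorphic graph
$$\Sigma=\{x_1=\varphi(x'),\ x'\in\D_{2\rho}^{2d}\},\quad\rho>0,$$
such that $(f_\lambda)_{\lambda\in\Sigma}$ is of black hole type, with $c_1(\lambda)\in K_\lambda$ and $\K_\lambda\cap X_\lambda=\emptyset$.
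\end{proposition}

\begin{proof}
Conjugate by translations so that $c_1\equiv0$, and apply Lemma \ref{lm:window} on the axis $\{x'=0\}$. Fix a large $n$, and then a small $\rho$, so that the maps
$$F_{\zeta,x'}(z):=\epsilon_n^{-1}f^{p_n}_{(s_n(\zeta),x')}(\epsilon_nz)$$
are as close as we wish to $Q_\zeta(z)$ on $\D_{20}\times\D_{20}$, for all $x'\in\D_{2\rho}^{2d}$. For $|\zeta|<3$ they restrict to an analytic family of quadratic-like maps with range $\D_5$. The set of $(\zeta,x')$ for which $F_{\zeta,x'}$ is hybrid equivalent to $Q_{\zeta_*}$ is analytic. By Lemma \ref{lm:McM}, it has exactly one point above each $x'$, and this point satisfies $|\zeta-\zeta_*|<1/2$. It is therefore the graph of a holomorphic function $\zeta(x')$. We set $\varphi(x'):=s_n(\zeta(x'))$ and $p:=p_n$.

For $\lambda\in\Sigma$, the set $K_\lambda$ lies within distance $O(\epsilon_n)$ of $c_1$. It is thus disjoint from $X_\lambda$ and, by the last assertion of Lemma \ref{lm:window}, from $f_\lambda^j(K_\lambda)$ for $0<j<p$. Since $f_\lambda^{p-j}$ maps $f_\lambda^j(K_\lambda)$ onto $K_\lambda$, the sets $f_\lambda^j(K_\lambda)$, $0\leq j<p$, are disjoint from each other and from $X_\lambda$.
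\end{proof}

At the point $x'=0$ of $\Sigma$, the critical points $c_2,\ldots,c_m$ land on repelling cycles. Taking for $X$ the union of these cycles, Theorem \ref{tm:gap} already shows that this map has empty Fatou set and hyperbolic dimension less than $2$.

\subsection{Hausdorff dimension in parameter space: proof of Theorem \ref{tm:dim}.}
Let $\epsilon>0$. The map $f_0$ has a hyperbolic set of dimension greater than $2-\epsilon$. As $\PC(f_0)$ is finite, its intersection $Z'$ with some closed ball disjoint from $\PC(f_0)$ still has dimension greater than $2-\epsilon$. By Lemma \ref{lm:copies}, there is a hyperbolic set $X$ which contains, for $2\leq i\leq m$, the point $a_i$ and conformal copies $Z_{i,j}$ of $Z'$ converging to $a_i$. Choose $\Sigma\subset\Omega$ as in Proposition \ref{prop:tube}, so close to $f_0$ that the maps $h_\lambda^{-1}$ are uniformly $(1-\epsilon)$-H\"older.

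Fix $j$ so large that $|h_\lambda(y)-a_i(\lambda)|<\rho$ for all $\lambda\in\Sigma$, all $i\geq2$ and all $y\in Z_{i,j}$. Set $v_i(\lambda):=f_\lambda^{k_0}(c_i(\lambda))$ and
$$\mathcal E:=\{\lambda\in\Sigma\ |\ v_i(\lambda)\in h_\lambda(Z_{i,j})\text{ for }2\leq i\leq m\}.$$
By Theorem \ref{tm:gap}, every map in $\mathcal E$ has empty Fatou set and hyperbolic dimension less than $2$. For $\lambda\in\mathcal E$ set $y_i(\lambda):=h_\lambda^{-1}(v_i(\lambda))$, and consider the map
$$\pi:=(y_2,\ldots,y_m,\tau):\mathcal E\longrightarrow Z_{2,j}\times\cdots\times Z_{m,j}\times\D_{2\rho}^3.$$
It is onto. Indeed, given $(y_2,\ldots,y_m,\tau)$, the system $x_i=h_\lambda(y_i)-a_i(\lambda)$, $2\leq i\leq m$, with $\lambda=(\varphi(x'),x')$, has a solution $(x_2,\ldots,x_m)\in\overline{\D}_\rho^{\,m-1}$ by Brouwer's theorem.

The map $\pi$ is also $(1-\epsilon)$-H\"older. Indeed, $v_i(\lambda)$ and $h_\lambda(y)$ are uniformly Lipschitz in $\lambda$ near $f_0$. Writing $y=y_i(\lambda)$ and $y'=y_i(\lambda')$, we thus have
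$$|h_\lambda(y)-h_\lambda(y')|\leq|v_i(\lambda)-v_i(\lambda')|+|h_{\lambda'}(y')-h_\lambda(y')|\leq C\|\lambda-\lambda'\|,$$
and it remains to apply $h_\lambda^{-1}$. Since the dimension of a product is at least the sum of the dimensions of its factors,
$$\dim_H\mathcal E\geq(1-\epsilon)\big((2d-3)(2-\epsilon)+6\big).$$
Letting $\epsilon\to0$ gives the bound $4d$. \qed

\subsection{Prescribing the hyperbolic dimension: proof of Theorem \ref{tm:main}.}
The value $\delta=2$ is attained by $f_0$. Let $q$ be the period of $a_2$. There is $r_0>0$ such that, for $f_\lambda$ close to $f_0$, the only orbit of $f_\lambda^q$ contained in $\overline{B}(a_2(\lambda),r_0)$ is that of $a_2(\lambda)$. Fix $\epsilon<r_0/10$, small compared with $1/\max|Df_0|$, and let $X$ be given by Lemma \ref{lm:mesh}. Let $X'$ be the union of $X$ and the cycles of $a_2,\ldots,a_m$, and extend the motion $h_\lambda$ of $X'$ to $\p^1$.

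Apply Proposition \ref{prop:tube} to $X'$. We take $\Sigma\subset\Omega$ so close to $f_0$ that, on $\Sigma$, the map $f_\lambda$ is $\epsilon$-close to $f_0$ and $h_\lambda$ is $\epsilon$-close to the identity. We restrict to the disc
$$S:=\Sigma\cap\{x_3=\cdots=x_m=0,\ \tau=0\},$$
parametrized by $s=x_2\in\D_{2\rho}$. Denote by $\phi_s$ the corresponding rational maps, and set
$$\xi_k(s):=\phi_s^k(c_2(s))\quad\text{and}\quad\Pi_k:=\{s\in S\ |\ \xi_k(s)\in h_s(X)\}.$$
The sets $\Pi_k$ are closed in $S$ and increase with $k$, and $\Pi_0=\emptyset$. Along $S$, the critical points $c_3,\ldots,c_m$ land on $h_s(X')$ after $k_0$ steps. By Theorem \ref{tm:gap}, the maps $\phi_s$ with $s\in\Pi_k$ have empty Fatou set, and the function
$$\Delta(s):=\dhyp(\phi_s)$$
is continuous and less than $2$ on $\Pi_k$. We need two more facts about these sets.

\begin{lemma}\label{lm:para}
\begin{enumerate}
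\item If $A\subset S\setminus\Pi_k$ is connected, then $\diam\xi_j(A)\leq3\epsilon$ for all $j\leq k$.
\item A Jordan curve in $S\setminus\Pi_k$ surrounds no point of $\Pi_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The continuous map $s\mapsto h_s^{-1}(\xi_j(s))$ sends $A$ into one component of $\p^1\setminus X$, which gives (1).

We prove (2) by induction, the case $k=0$ being trivial. Let $\gamma\subset S\setminus\Pi_{k+1}$ be a Jordan curve, bounding a closed disc $A\subset S$. By the induction hypothesis, $A\cap\Pi_k=\emptyset$. By (1),
$$\diam\xi_{k+1}(A)\leq(3\max|Df_0|+2)\,\epsilon.$$
For $x\in X$, the equation $\xi_{k+1}(s)=h_s(x)$ has no solution on $\gamma$. Both sides are holomorphic in $s$, so the number $n(x)$ of its solutions in $A$, counted with multiplicity, is finite and locally constant in $x$. As $X$ is connected, $n(x)$ is constant. As $X$ is $\epsilon$-dense in $\p^1$ and $\xi_{k+1}(A)$ is small, some $x\in X$ is at distance more than $\epsilon$ from $\xi_{k+1}(A)$. For this point $n(x)=0$. Hence $n\equiv0$, that is, $A\cap\Pi_{k+1}=\emptyset$.
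\end{proof}

\begin{lemma}\label{lm:large}
For every $\delta<2$, there are parameters $s\in\bigcup_k\Pi_k$ arbitrarily close to $0$ such that $\Delta(s)>\delta$.
\end{lemma}

\begin{proof}
Lemma \ref{lm:window} applies to $(\phi_s)$ and $c_2$. Indeed, $\J_{\phi_0}=\p^1$ by Theorem \ref{tm:gap}, and $\xi_{k_0}(s)-a_2(s)=s$. The $\phi_0$-orbit of $c_1$ stays in $\K$, which does not contain $c_2$. The orbits of the other critical values are finite and close to $\PC(f_0)$, so they avoid $C(\phi_0)$.

Misiurewicz parameters are dense in $\partial\Mand$. By Theorem \ref{tm:Sh} and lower semicontinuity, there is thus $\zeta_0$ such that $\dhyp(Q_{\zeta_0})>\delta$ and $0$ lands on a repelling cycle of $Q_{\zeta_0}$. By the stability of hyperbolic sets, there is a disc $B\ni\zeta_0$ such that, for $n$ large and $\zeta\in B$, the map $F_{n,\zeta}$ has a hyperbolic set of dimension greater than $\delta$. So $\Delta>\delta$ on $s_n(B)$.

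By Hurwitz's theorem, for $n$ large there is a parameter in $s_n(B)$ at which $c_2$ lands on a repelling cycle non-persistently. The family $(\xi_k)$ is therefore not normal on $s_n(B)$. By Montel's theorem it cannot avoid the motions of three points of $X$, so $s_n(B)$ meets some $\Pi_k$. Finally, $s_n(B)$ tends to $0$.
\end{proof}

We can now conclude. If $|s|=\rho$, then $\xi_{k_0}(s)\neq a_2(s)$, so $\dist(\xi_{k_0+jq}(s),a_2(s))>r_0$ for some $j$. By compactness, we may take $j\leq j_0$ with $j_0$ independent of $s$. Choose $\rho'<\rho$ such that $\dist(\xi_{k_0+jq}(s),a_2(s))<\epsilon$ for all $|s|\leq\rho'$ and $j\leq j_0$, and set $k_1:=k_0+j_0q$. The point $a_2(s)$ varies by at most $2\epsilon$ on $S$, and $r_0>10\epsilon$. Lemma \ref{lm:para}(1) thus shows that
\begin{equation}\label{eq:cross}
\text{every connected subset of $S$ meeting both $\D_{\rho'}$ and $\partial\D_\rho$ meets $\Pi_{k_1}$.}
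\end{equation}
In particular, the compact set $\Pi_{k_1}\cap\overline{\D}_\rho$ is not empty. Let $\delta_0<2$ be the maximum of $\Delta$ on it.

Let $\delta\in[\delta_0,2)$. By Lemma \ref{lm:large}, there are $k\geq k_1$ and $s_*\in\Pi_k\cap\D_{\rho'}$ with $\Delta(s_*)>\delta$. Let $A$ be the component of the compact set $\Pi_k\cap\overline{\D}_\rho$ which contains $s_*$. If $A$ did not meet $\partial\D_\rho$, it would be surrounded by a Jordan curve in $\D_\rho\setminus\Pi_k$, contrary to Lemma \ref{lm:para}(2). By \eqref{eq:cross}, $A$ therefore contains a point of $\Pi_{k_1}$, where $\Delta\leq\delta_0\leq\delta$. Since $\Delta$ is continuous on the connected set $A$, there is $s\in A$ with $\Delta(s)=\delta$. The map $\phi_s$ belongs to $\Omega$, its Julia set is $\p^1$ and its hyperbolic dimension is $\delta$. \qed

\end{document}
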